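# A polynomial Kazhdan–Margulis theorem for hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a finite-volume hyperbolic $n$-manifold, all but an exponentially small proportion of the points have injectivity radius at least $c/n^4$. We also prove that the volume is at least $e^{-O(n\log n)}$; for closed manifolds of odd dimension the previous bound was $e^{-O(n^2)}$. Finally, we show that in even dimensions the best constant in Gromov's inequality between Betti numbers and volume of closed hyperbolic manifolds is $n^{\Theta(n)}$.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^n$ be a complete hyperbolic manifold of finite volume, not necessarily orientable. By Kazhdan and Margulis [KM], $M$ contains an embedded ball whose radius depends only on $n$, so its volume is bounded below. We study how much of $M$ can be thin, and how small its volume can be, as $n\to\infty$.

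### Previous results

The following are the best bounds I know of.

- **Embedded balls.** The general bounds on the radius are exponentially small. They are due to Buser–Karcher [BK], Martin [Ma], Friedland–Hersonsky [FH] and Kellerhals [Ke2], who obtains $1/((n+3)\pi^{n-1})$ for orientable manifolds. For manifolds with a cusp, Gendulphe [Gen] found one ball of radius $\operatorname{arccosh}(\sqrt5/2)$ in every dimension; see also [Sa].
- **Volume.** A lower bound $e^{-O(n\log n)}$ is known in even dimensions, by Gauss–Bonnet, and for cusped manifolds [Ke1]. For closed manifolds of odd dimension, the balls above give only $e^{-O(n^2)}$. The bound of Adeboye–Wei [AW], which also covers orbifolds, is $e^{-O(n^2\log n)}$. See [Be, §5] and [BB, §6].
- **The thin part.** Its relative volume tends to zero uniformly in each fixed dimension [Gel, AB]. Gelander, Levit and Margulis [GLM] proved a power law for general semisimple groups. For $\mathrm{SO}(n,1)$ their explicit exponent is $n^{-\Theta(n)}$.
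- **Betti numbers.** Gromov proved $\sum_k b_k(M)\le\beta_n\operatorname{vol}(M)$ [BGS]. The constant comes from the Margulis lemma, whose known constants are exponentially small.

In his ICM survey, Belolipetsky [Be, §5] calls improving the Margulis constant an important open problem and speculates that a polynomial bound exists. We prove, for manifolds, the bounds on balls and volume that such a constant would give.

### New results

**Theorem 1.** There are absolute constants $n_0$ and $C$ such that every finite-volume hyperbolic manifold $M$ of dimension $n\ge n_0$ satisfies the following.

(a) For every $\varepsilon>0$,
$$\operatorname{vol}\{x:\operatorname{inj}(x)\le\varepsilon\}\le (Cn^4\varepsilon)^{n-2}\operatorname{vol}(M).$$
In particular, $M$ contains an embedded ball of radius $1/(2Cn^4)$.

(b) $\operatorname{vol}(M)\ge n^{-9n/2}$.

(c) If $M$ is closed, then $\sum_k b_k(M;\mathbb R)\le n^{9n/2}\operatorname{vol}(M)$.

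Cusps show that the exponent $n-2$ in (a) cannot be raised above $n-1$. For even $n$, Gauss–Bonnet gives
$$\sum_k b_k\ge|\chi(M)|=\frac{2\operatorname{vol}(M)}{\operatorname{vol}(S^n)}=n^{n/2}e^{-O(n)}\operatorname{vol}(M),$$
so (c) is optimal up to the number $9/2$.

We do not prove a polynomial bound for the Margulis constant itself, and we do not treat orbifolds. The powers of $n$ are not optimized, and $n_0$ is very large.

### Method

Gendulphe's key observation is that a maximal cusp cannot be narrow, whatever the dimension. Its horoball touches a translate, and no nontrivial element preserves both. We use this directly for cusps. For short closed geodesics we prove an averaged substitute, which rests on the corresponding fact that no nontrivial element preserves two distinct axes.

It follows that every thin region leads to a place where $M$ is at least two-dimensional at polynomial scales (§3). Away from such places, $M$ consists of necks that do not branch (§4). On the other hand, the nontrivial elements of $\Gamma$ can account only for one-dimensional growth of the heat trace (Lemma 4). The remaining growth must come from the identity, whose contribution is proportional to the volume (§5).

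## 2. Tools

Throughout, $n$ is larger than a suitable absolute constant, and $c,C$ denote positive absolute constants that may change from line to line. Balls are closed, and $X^r$ is the closed $r$-neighbourhood of $X$. A set is *$\delta$-separated* if its points are at mutual distance at least $\delta$. We write $P(X,\delta)$ for the largest size of a $\delta$-separated subset of $X$, and $d_g(x)=d(x,gx)$.

### Coordinates

Given a geodesic line $L$, parametrize the hyperboloid by
$$\big(\sqrt{1+|y|^2}\cosh\tau,\ \sqrt{1+|y|^2}\sinh\tau,\ y\big),\qquad(\tau,y)\in\mathbb R\times\mathbb R^{n-1},$$
with $L=\{y=0\}$. Then $|y|=\sinh d(x,L)$, the volume element is $d\tau\,dy$, and
$$\cosh d(x,x')=\sqrt{1+|y|^2}\sqrt{1+|y'|^2}\cosh(\tau-\tau')-\langle y,y'\rangle.\tag{1}$$
A loxodromic element with axis $L$ has the form $g(\tau,y)=(\tau+\ell,Ay)$ with $A\in O(n-1)$, so
$$4\sinh^2(d_g/2)=4\sinh^2(\ell/2)(1+|y|^2)+|y-Ay|^2.\tag{2}$$
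Since $\Gamma$ is discrete and acts freely, the stabilizer of an axis is infinite cyclic.

For a parabolic fixed point we use the upper half-space $\{(y,z):z>0\}$, with the fixed point at $\infty$. Its stabilizer $\Gamma_\infty$ preserves $z$ and acts freely and cocompactly on $\mathbb R^{n-1}$ by Euclidean isometries. For $g\in\Gamma_\infty$,
$$2\sinh(d_g/2)=|gy-y|/z.\tag{3}$$

**Lemma 2 (contraction).** Let $x_1,x_2\in B(x,2)\subset M$ and $0<\theta\le1$. Let $x_i'$ lie on a minimizing geodesic from $x$ to $x_i$, at distance $\theta\, d(x,x_i)$ from $x$. Then $d(x_1',x_2')\ge\frac\theta2 d(x_1,x_2)$. Consequently, for $r\le2$,
$$P(B(x,\theta r),\theta\delta/2)\ge P(B(x,r),\delta).$$

*Proof.* By Toponogov's theorem it suffices to check this in $\mathbb H^2$. There the exponential map does not decrease distances, and it is $2$-Lipschitz on the ball of radius $2$. ∎

### The heat kernel

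Let $K_t(r)$ be the kernel of $e^{t\Delta}$ on $\mathbb H^n$, and let $p_t$ be the heat kernel of $M$. Put
$$H_t(X)=\int_Xp_t(x,x)\,dx=\int_X\sum_{g\in\Gamma}K_t(d_g(\tilde x))\,dx,\qquad G_t(r)=(4\pi t)^{-n/2}e^{-r^2/4t}.$$

**Lemma 3.** Let $0<t\le n^{-2}$ and $t'=t/(1+nt)\in[t/2,t]$. Then:

(i) $e^{-1}G_{t'}\le K_t\le G_t$.

(ii) $H_t(X)\le e^{8\delta^2/t}P(X,\delta)$ for compact $X$ and $\delta>0$.

(iii) $H_t(B(x,r))\ge e^{-11n^2t/r^2}$ for $0<r\le1$.

*Proof.* (i) On $\mathbb H^n$ we have $\Delta r^2=2+2(n-1)r\coth r\in[2n,\,2n+nr^2]$. The lower bound gives $(\Delta-\partial_t)G_t\le0$. Now put
$$\sigma=\frac1{4t}+\frac n4,\qquad u=(4\pi t)^{-n/2}e^{-n^2t/2-\sigma r^2}.$$
The upper bound on $\Delta r^2$ gives
$$(\Delta-\partial_t)u\ge r^2\Big(4\sigma^2-n\sigma-\frac1{4t^2}\Big)u\ge0.$$
Both functions have Gaussian decay and tend to the Dirac mass as $t\to0$. The comparison principle gives $u\le K_t\le G_t$. Finally, $u=e^{-n^2t/2}(1+nt)^{-n/2}G_{t'}\ge e^{-1}G_{t'}$.

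(ii) Wang's Harnack inequality [Wa] states that on a complete manifold with $\mathrm{Ric}\ge-\kappa$, every bounded $f\ge0$ satisfies
$$\big(e^{t\Delta/2}f(x)\big)^2\le e^{t\Delta/2}(f^2)(x')\,\exp\frac{\kappa\, d(x,x')^2}{1-e^{-\kappa t}}.$$
Here $\kappa=n-1$ and $\kappa t\le1$, so the last factor is at most $e^{2d(x,x')^2/t}$.

Let $x$ belong to a ball $B$ of radius $\delta$, and take $f=p_{t/2}(x,\cdot)$. Then $e^{t\Delta/2}f(x)=\int f^2=p_t(x,x)$. Integrating over $x'\in B$ gives $p_t(x,x)\operatorname{vol}(B)\le e^{8\delta^2/t}$. Hence $H_t(B)\le e^{8\delta^2/t}$. The set $X$ is covered by $P(X,\delta)$ such balls.

(iii) Let $f=(r-d(x,\cdot))_+$. The Bishop–Gromov inequality gives
$$\frac{\operatorname{vol}B(x,r)}{\operatorname{vol}B(x,r-r/n)}\le(1-1/n)^{-n}e^r\le 11.$$
Thus $\|\nabla f\|_2^2\le11n^2r^{-2}\|f\|_2^2$. By the spectral theorem and Jensen's inequality, $\langle e^{t\Delta}f,f\rangle\ge e^{-11n^2t/r^2}\|f\|_2^2$. Since $p_t(x_1,x_2)^2\le p_t(x_1,x_1)p_t(x_2,x_2)$, Cauchy–Schwarz also gives $\langle e^{t\Delta}f,f\rangle\le H_t(B(x,r))\|f\|_2^2$. ∎

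We use the standard unfolding identity. For $\varphi\ge0$ and measurable $X\subset M$ with preimage $\tilde X\subset\mathbb H^n$,
$$\int_X\sum_{g\ne1}\varphi(d_g)=\sum_{[g]\ne1}\int_{\Gamma_g\backslash\tilde X}\varphi(d_g).\tag{4}$$
The right-hand sum runs over conjugacy classes, and $\Gamma_g$ is the centralizer of $g$.

**Lemma 4 (dilation).** If $\varphi\ge0$ is nonincreasing and $\mu\ge1$, then
$$\mu^{n-1}\int_X\sum_{g\ne1}\varphi(\mu d_g)\le\int_{X^{\log\mu}}\sum_{g\ne1}\varphi(d_g).$$

*Proof.* Fix $g\ne1$. Set $\Phi(\tau,y)=(\tau,\mu y)$ if $g$ is loxodromic, and $\Phi(y,z)=(y,z/\mu)$ if $g$ is parabolic. In both cases $\Phi$ is a diffeomorphism commuting with $\Gamma_g$. It multiplies volume by $\mu^{n-1}$ and moves points by at most $\log\mu$. By (2) or (3),
$$\sinh\big(d_g(\Phi x)/2\big)\le\mu\sinh\big(d_g(x)/2\big)\le\sinh\big(\mu d_g(x)/2\big).$$
Thus $\varphi(d_g\circ\Phi)\ge\varphi(\mu d_g)$. Change variables in each term of (4). ∎

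## 3. Wide points

Fix the two scales
$$a=n^{-1},\qquad s=n^{-7/2},\qquad\text{so that }(a/s)^2=n^5.$$
Call $x\in M$ **wide** if $P(B(x,2a),s)\ge n^5/1280$. Let $Z$ be the set of wide points. We also call a point of $\mathbb H^n$ wide if its image is wide.

Comparing areas gives the following criterion.

> (∗) If $B(x,a)$ contains an isometric copy of a region of $\mathbb H^2$ with at least a quarter of the area of a disc of radius $a$, then $x$ is wide.

Indeed, covering such a region takes at least $(a/s)^2/4$ discs of radius $s$.

### Cusps

Put a parabolic fixed point at $\infty$. Normalize so that $\mathcal B=\{z>1\}$ is the largest horoball there that is disjoint from its translates by $\Gamma\setminus\Gamma_\infty$. Let $D$ be the diameter of the flat manifold $F=\Gamma_\infty\backslash\mathbb R^{n-1}$.

**Lemma 5.** Every nontrivial translation in $\Gamma_\infty$ has length at least $1$, and $D\ge1/2$. Every point $(y,z)$ with $2\le z\le4D$ is wide.

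*Proof.* We begin with the tangency argument of [Gen, §3], which goes back in dimension three to Adams [Ad]. By maximality, a translate $\mathcal B'$ is tangent to $\mathcal B$. It is a Euclidean ball of diameter $1$, based at some $y_0$. A nontrivial $h\in\Gamma_\infty$ cannot preserve $\mathcal B'$, because it would then fix the tangency point. So $h\mathcal B'$ is disjoint from $\mathcal B'$, and $|hy_0-y_0|\ge1$. This proves the first sentence.

Every point of $F$ is the start of a minimizing segment of length $D/2$. Lift such a segment to a segment $J$ starting at $y$. The strip $J\times(0,\infty)$ maps to $\Gamma_\infty\backslash\mathbb H^n$ preserving distances. It contains a half-disc of radius $a$ centred at $(y,z)$, because $z\sinh a\le D/2$.

Elements outside $\Gamma_\infty$ move this half-disc out of $\mathcal B$, hence to distance at least $\log2-a>2a$ from itself. So its distances are also preserved in $M$, and (∗) applies. ∎

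### Short geodesics

A geodesic of polynomially small length is not known to have a large embedded tube, so we cannot use a single tangency. We average over the powers of its generator instead. The next lemma uses positivity of the Fejér kernel, as in classical power-sum estimates.

**Lemma 6.** Let $A\in O(n-1)$ and $q=e^{-1/n}$, and let $m\ge n^{3/2}/2$ be an integer. Then
$$\frac1m\sum_{k=1}^m\frac1{\det(I-qA^k)}\ge\exp(n^{1/4}).$$

*Proof.* Put $N=n-1$ and $b=n^{1/3}$. For functions on $\mathbb Z$ define
$$\mathbb E\,\psi=\frac1m\sum_{|k|<m}\Big(1-\frac{|k|}m\Big)\psi(k).$$
Then $\mathbb E\,1=1$, and for every real $\theta$,
$$\mathbb E\,e^{ik\theta}=\Big|\frac1m\sum_{j=0}^{m-1}e^{ij\theta}\Big|^2\ge0.$$
Expanding in eigenvalues, we see that every product of functions $k\mapsto\operatorname{tr}A^{jk}$ has nonnegative mean. Define
$$T(k)=\frac{\operatorname{tr}A^k}N,\qquad w=(1+bT)^2,\qquad f(k)=-\log\det(I-qA^k)=\sum_{j\ge1}\frac{q^j}j\operatorname{tr}A^{jk}.$$
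We have $\mathbb E\,T\ge0$ and $\mathbb E\,w\ge1$. Keeping only the diagonal terms in $T^2=T\overline T$ gives $\mathbb E\,T^2\ge1/N$. Therefore
$$\mathbb E(wf)\ge qN\,\mathbb E(wT)\ge qN\big(\mathbb E\,T+2b\,\mathbb E\,T^2\big),$$
$$b\,\mathbb E\,w\le2b^2\,\mathbb E\,T+b(N+b^2)\,\mathbb E\,T^2.$$
For large $n$ we have $2b^2\le qN$ and $N+b^2\le2qN$. Hence $\mathbb E(wf)\ge b\,\mathbb E\,w$.

Let $\mathbb E'$ denote the same sum with the term $k=0$ omitted. For large $n$,
$$\frac{w(0)}m\le\frac12,\qquad\frac{w(0)f(0)}m\le\frac{(1+b)^2\,n\log(2n)}m\le\frac b2.$$
So $\mathbb E'w\ge1/2$ and $\mathbb E'(wf)\ge\frac b2\,\mathbb E'w$. Jensen's inequality gives $\mathbb E'(we^f)\ge\frac12e^{b/2}$. Since $w\le(1+b)^2$ and $f$ is even,
$$\frac1m\sum_{k=1}^me^{f(k)}\ge\frac{e^{b/2}}{4(1+b)^2}\ge\exp(n^{1/4}).\qquad∎$$

**Proposition 7.** Every point $x$ on a closed geodesic of length $\ell\le n^{-3}$ is wide.

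*Proof.* We may assume the geodesic is primitive, with generator $g(\tau,y)=(\tau+\ell,Ay)$. Put
$$t=n^{-3}/4,\qquad m=\lfloor n^{-3/2}/\ell\rfloor,\qquad E_k=e^{1/(2n)}(I-qA^k).$$
Then $m\ge n^{3/2}/2$, and
$$|E_ky|^2=|y-A^ky|^2+4\sinh^2\!\big(\tfrac1{2n}\big)|y|^2.$$
Suppose $1\le k\le m$ and $|E_ky|\le1/n$. Then $|y|\le1$, so $(\tau,y)$ projects into $B(x,1)$ for every $\tau$. By (2),
$$d_{g^k}(\tau,y)^2\le4n^{-3}+|E_ky|^2.$$

The elements $g,\dots,g^m$ are pairwise nonconjugate, since their translation lengths differ. Each has a unique axis, so each has centralizer exactly $\langle g\rangle$. By (4) and Lemma 3(i),
$$H_t(B(x,1))\ge c\,\ell\sum_{k=1}^m\int_{|E_ky|\le1/n}(4\pi t')^{-n/2}e^{-|E_ky|^2/4t'}\,dy.$$
A centred Gaussian vector in $\mathbb R^{n-1}$ with covariance $2t'I$ has mean square norm at most $1/(2n^2)$. Its norm is therefore at most $1/n$ with probability at least $1/2$. Substituting $\xi=E_ky$ and applying Lemma 6, we get
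$$H_t(B(x,1))\ge\frac{c\,\ell}{\sqrt t}\sum_{k=1}^m\frac1{\det E_k}\ge\frac cm\sum_{k=1}^m\frac1{\det(I-qA^k)}\ge c\exp(n^{1/4}).$$
By Lemma 3(ii), $P(B(x,1),\sqrt t)\ge n^5$. Now apply Lemma 2 with $\theta=a$, noting that $a\sqrt t/2\ge s$. ∎

The next lemma handles points that lie deep in a tube but possibly far from its core.

**Lemma 8.** If a loxodromic $g\in\Gamma$ satisfies $d_g(x)\le1000^{-n-1}$, then $x$ is wide.

*Proof.* Let $L$ be the axis of $g$. We first show, by the classical Zassenhaus argument, that every $h\in\Gamma$ with $d_h(x)\le1$ preserves $L$.

Use the operator norm on $O(n,1)$, with $x$ as base point, so that $\|h^{\pm1}\|=e^{d_h(x)}$. Write $g$ as a transvection of length $d_g(x)$ times an orthogonal map $U$ fixing $x$. Dirichlet's approximation theorem gives $1\le j\le1000^n$ with $\|U^j-I\|\le2\pi/1000$. Also $\|g^j-U^j\|\le e^{jd_g(x)}-1\le e^{1/1000}-1$. So $u=g^j$ satisfies $\|u-I\|\le1/64$, and $v_0=huh^{-1}$ satisfies $\|v_0-I\|\le1/8$.

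Define $v_{i+1}=uv_iu^{-1}v_i^{-1}$. Inductively,
$$\|v_{i+1}-I\|\le2\|u-I\|\,\|v_i-I\|\,\|u^{-1}\|\,\|v_i^{-1}\|\le\tfrac12\|v_i-I\|.$$
By discreteness some $v_i$ equals $I$. If $v_{i+1}$ preserves $L$, then so does the loxodromic element $v_iu^{-1}v_i^{-1}$. Its axis is $v_iL$, so $v_iL=L$. Descending, $v_0$ preserves $L$. Its axis is $hL$, so $hL=L$.

Let $A$ be the rotational part of a generator of the stabilizer of $L$. Choose an $A$-invariant orthogonal splitting $\mathbb R^{n-1}=V_1\oplus V_2$ with both summands nonzero. There are unit vectors $e_i\in V_i$ and a number $\tau_0$ such that $x$ lies in
$$Q=\{(\tau_0,\alpha e_1+\beta e_2):\alpha,\beta\ge0\},$$
which is a quadrant in a totally geodesic plane. For points of $Q$ we have $\langle y,A^ky'\rangle\le\langle y,y'\rangle$ for all $k$. By (1), $Q$ maps to the quotient by the stabilizer of $L$ preserving distances.

All other elements move $x$ by more than $1>4a$. So $Q\cap B(x,a)$ maps to $M$ preserving distances. Folding along the two sides of $Q$ shows that this set has at least a quarter of the area of the disc. Apply (∗). ∎

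**Proposition 9.** The set $Z$ is nonempty and compact. Every $x\in M$ satisfies
$$d(x,Z)\le9n+\log^+(1/\operatorname{inj}(x)).$$
If $M$ is closed, then $d(x,Z)\le9n$.

*Proof.* The set $Z$ is closed, since separated configurations pass to limits. Far out in a cusp, the cross-sections have diameter at most $s/2$. There the values of $\log z$ on an $s$-separated set are $s/2$-separated, so $P(B(x,2a),s)\le8a/s+1$. Hence $Z$ is compact.

If $\operatorname{inj}(x)\ge n^{-3}/2$, the ball $B(x,n^{-3}/4)$ is isometric to a ball in $\mathbb H^n$. By comparing volumes, it contains at least $(\sqrt n/4)^n$ points that are $s$-separated. So $x$ is wide. Otherwise, lift $x$ and choose $g\ne1$ with $d_g(x)\le n^{-3}$.

*Suppose $g$ is loxodromic,* and write $x=(\tau,y)$. If $|y|\le e^{8n}$, then $x$ is within $8n+1$ of the axis, which is wide by Proposition 7. Otherwise let $x'=(\tau,e^{-8n}y)$. Then $d(x,x')\le8n$, and (2) gives $d_g(x')\le2e^{-8n}\le1000^{-n-1}$. So $x'$ is wide by Lemma 8.

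*Suppose $g$ is parabolic,* and write $x=(y,z)$ as in Lemma 5. By Bieberbach's theorem, the rotational part of $g$ has finite order $j$ and preserves a lattice. Reduction modulo $3$ preserves this order, by Minkowski's lemma. The powers of a matrix in $GL_{n-1}(\mathbb F_3)$ span a space of dimension at most $n-1$, so $j\le3^n$. Now $g^j$ is a nontrivial translation. Lemma 5 and (3) give
$$1\le|g^jy-y|\le j\,|gy-y|\le3^nz.$$
Thus if $z\le4D$, then $x$ is within $\log(2\cdot3^n)\le9n$ of a wide point.

If $z>4D$, use a noncontractible loop of length at most $2D$ through the image of $y$ in $F$. It gives $\operatorname{inj}(x)\le D/z$. The wide point $(y,4D)$ is then at distance $\log(z/4D)\le\log(1/\operatorname{inj}(x))$ from $x$. ∎

## 4. Necks do not branch

**Lemma 10.** Let $\gamma:[-3a,3a]\to M$ be a minimizing unit-speed geodesic such that $\gamma(0)$ is not wide. Then every $p\in B(\gamma(0),a)$ is at distance less than $a/4$ from $\gamma$.

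*Proof.* Put $\rho(u)=d(p,\gamma(u))$, and suppose that its minimum $h=\rho(u_0)$ is at least $a/4$. Then $h\le a$ and $|u_0|\le2a$. Let $\eta=a/20$ and $J=[u_0-\eta,u_0+\eta]$.

We first show that $\rho$ is $\frac12$-Lipschitz on $J$. The function $\cosh\rho$ is the minimum of finitely many functions $\psi(u)=\cosh d(\tilde p,\tilde\gamma(u))$, where $\tilde p$ ranges over lifts of $p$. Each satisfies $\psi''=\psi$ and $\psi\ge\cosh h$. One of them attains the value $\cosh h$ at the interior point $u_0$, so it equals $\cosh h\cosh(u-u_0)$.

If $\psi$ realizes the minimum at $u\in J$, it follows that $\psi(u)\le\cosh h\cosh\eta$. Moreover,
$$\cosh h\le\psi(u\pm\eta)=\psi(u)\cosh\eta\pm\psi'(u)\sinh\eta.$$
Hence $|\psi'(u)|\le\cosh h\sinh\eta$. So $|\rho'|\le\coth h\sinh\eta\le1/2$ almost everywhere on $J$.

For $u\in J$, choose a minimizing unit-speed geodesic $\sigma_u$ from $p$ to $\gamma(u)$. If $u,v\in J$ and $\rho(u)\le\rho(v)$, then
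$$d\big(\sigma_u(\rho(u)),\sigma_v(\rho(u))\big)\ge|u-v|-|\rho(u)-\rho(v)|\ge|u-v|/2.$$
Since $h\le\rho(u)\le2h$, Lemma 2 gives
$$d(\sigma_u(r),\sigma_v(r))\ge|u-v|/16\qquad\text{for }h/2\le r\le h.$$

Let $u$ range over a $16s$-separated subset of $J$ of size at least $a/(160s)$. Let $r$ range over an $s$-separated subset of $[h/2,h]$ of size at least $a/(8s)$. Since $d(p,\sigma_u(r))=r$, all the points $\sigma_u(r)$ are $s$-separated. They lie in $B(\gamma(0),2a)$, and there are at least $n^5/1280$ of them. So $\gamma(0)$ is wide, a contradiction. ∎

Define
$$W=P(Z^{3a},a/2).$$
By Proposition 9, $1\le W<\infty$.

**Proposition 11.**

(i) $P(Z^R,8a)\le2nRW$ for every $R\ge1$.

(ii) $Z^{4a}$ contains at least $n^5W/1280$ disjoint balls of radius $s/200$.

*Proof.* Let $x_1,\dots,x_W$ be $a/2$-separated points of $Z^{3a}$. By maximality, the balls $B(x_i,a/2)$ cover $Z^{3a}$.

(i) We label the points of $Z^R$ so that two points with the same label are at distance less than $8a$.

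If $d(x,Z)<6a$, label $x$ by an index $i$ with $d(x,x_i)\le7a/2$. These labels have the required property.

Otherwise choose a shortest unit-speed geodesic $\gamma_x$ from $Z$ to $x$, so that $d(\gamma_x(u),Z)=u$. Label $x$ by $(i,\lfloor d(x,Z)/a\rfloor)$, where $d(\gamma_x(3a),x_i)\le a/2$. In all there are at most $2nRW$ labels.

Let $x,x'$ have the same label of the second kind. Put
$$T=\min\big(d(x,Z),d(x',Z)\big)-3a,\qquad f(u)=d(\gamma_x(u),\gamma_{x'}(u))\quad(3a\le u\le T).$$
We claim that $f(u)\le a$ implies $f(u)<a/2$. The point $\gamma_x(u)$ is not wide, so Lemma 10 gives $v$ with $d(\gamma_{x'}(u),\gamma_x(v))<a/4$. Comparing distances to $Z$ gives $|u-v|<a/4$, which proves the claim.

Since $f$ is continuous and $f(3a)\le a$, it follows that $f(T)<a/2$. Therefore $d(x,x')\le3a+4a+f(T)<8a$.

(ii) Each $x_i$ is within $3a$ of a wide point, so $P(B(x_i,5a),s)\ge n^5/1280$. Lemma 2 with $\theta=1/40$ gives $P(B(x_i,a/8),s/80)\ge n^5/1280$. The balls $B(x_i,a/8)$ are at mutual distance at least $a/4$. Take the balls of radius $s/200$ about all the resulting points. ∎

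## 5. Proof of Theorem 1

Put $t_0=(s/n)^2=n^{-9}$ and $t_1=a^2=n^{-2}$. Proposition 11, together with parts (ii) and (iii) of Lemma 3, gives
$$H_{t_1}(Z^R)\le CnRW\quad(R\ge1),\tag{5}$$
$$H_{t_0}(Z^{4a})\ge cn^5W.\tag{6}$$

Let $\mu=(t_1'/t_0)^{1/2}\le n^{7/2}$, so that $G_{t_0}(r)=\mu^nG_{t_1'}(\mu r)$. By Lemma 3(i), Lemma 4 and (5), the nontrivial elements of $\Gamma$ contribute to (6) at most
$$\mu^n\int_{Z^{4a}}\sum_{g\ne1}G_{t_1'}(\mu d_g)\le e\mu\,H_{t_1}(Z^{4\log n})\le Cn^{9/2}(\log n)\,W.$$
For large $n$ this is less than half of the right side of (6). The identity contributes at most $(4\pi t_0)^{-n/2}\operatorname{vol}(M)$. Since $\sqrt{4\pi}>3$, we conclude that
$$W\le3^{-n}\,n^{9n/2}\operatorname{vol}(M).\tag{7}$$

**Part (b).** This follows from (7) and $W\ge1$.

**Part (c).** If $M$ is closed, then $M=Z^{9n}$ by Proposition 9. The Hodge Laplacian on $k$-forms equals $\nabla^*\nabla-k(n-k)$. By Kato's inequality [HSU], the heat trace of $\nabla^*\nabla$ on a metric vector bundle is at most the rank times the scalar heat trace. Hence
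$$b_k(M;\mathbb R)\le\binom nk e^{t_1k(n-k)}H_{t_1}(M)\le\binom nk e^{1/4}H_{t_1}(M).$$
Summing over $k$ and using (5) and (7),
$$\sum_kb_k(M;\mathbb R)\le Cn^2(2/3)^n\,n^{9n/2}\operatorname{vol}(M)\le n^{9n/2}\operatorname{vol}(M).$$

**Part (a).** We may assume $\varepsilon\le n^{-4}$, as the statement is otherwise trivial. For $0<\delta\le n^{-4}$ let
$$X_\delta=\{x:\delta/2<\operatorname{inj}(x)\le\delta\},\qquad\nu=\frac1{2\delta\sqrt n},\qquad R=9n+2\log(1/\delta).$$
By Proposition 9, the $(\log\nu)$-neighbourhood of $X_\delta$ lies in $Z^R$. At each point of $X_\delta$, some $g\ne1$ satisfies $\nu d_g\le n^{-1/2}$. For this $g$,
$$G_{t_1'}(\nu d_g)\ge(4\pi e)^{-n/2}n^n.$$
Lemma 4, Lemma 3(i) and (5) now give
$$\nu^{n-1}(4\pi e)^{-n/2}n^n\operatorname{vol}(X_\delta)\le eH_{t_1}(Z^R)\le CnRW.$$
Insert (7) and absorb fixed powers of $n$ into $C^n$:
$$\operatorname{vol}(X_\delta)\le C^nR\,(n^4\delta)^{n-1}\operatorname{vol}(M).$$
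Since $n^4\delta\le1$, we have $R\le Cn/(n^4\delta)$. Hence
$$\operatorname{vol}(X_\delta)\le C^n(n^4\delta)^{n-2}\operatorname{vol}(M).$$
Summing over $\delta=2^{-j}\varepsilon$ for $j\ge0$, and enlarging $C$, proves the inequality in (a). For $\varepsilon=1/(2Cn^4)$ the thin part has relative volume at most $2^{2-n}<1$, which gives the embedded ball. ∎
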